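# Quantization commutes with reduction on differentiable stacks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Riemann–Roch quantization is functorial on separated 1-shifted symplectic differentiable stacks, that is, on proper quasi-symplectic groupoids. A prequantized Lagrangian correspondence quantizes to an integer matrix indexed by Bohr–Sommerfeld states, and transverse composition becomes matrix multiplication. We also settle the Hochs–Landsman conjecture for proper cocompact actions of noncompact Lie groups. It holds for every Lie group whenever the reduced space is nonempty, and it can fail when the reduced space is empty.

## 1. Introduction

Lerman and Malkin [LM1] developed prequantization on stacks as a first step towards understanding "quantization commutes with reduction", or $[Q,R]=0$, in that setting. Laurent-Gengoux and Xu [LGX] prequantized quasi-symplectic groupoids, expecting that $[Q,R]=0$ "should be a general guiding principle for all momentum map theories". Landsman [La] proposed that it is a special case of the functoriality of quantization. We prove functoriality for all proper momentum map theories. We then treat the basic non-proper case, that of a noncompact group.

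### 1.1. Conventions

Orbifolds are separated and need not be effective. Actions on them, and locally free quotients, are meant in the sense of stacks [LM2]. A *prequantization* of $(M,\omega)$ is a Hermitian vector bundle $E$ with a unitary connection of curvature $-i\omega\,\mathrm{Id}$.

If $M$ is compact and symplectic, $Q(M)$ is the index of the Dirac operator $D$ on $\Lambda^{0,*}T^*M\otimes E$, for a compatible almost complex structure $J$. It is a virtual representation when a compact group acts. An action of a Lie group on $(M,E,\nabla)$ has a moment map defined by
$$\nabla_{\xi_M}-L_\xi=i\langle\mu,\xi\rangle,\qquad\text{so that}\qquad d\langle\mu,\xi\rangle=\iota_{\xi_M}\omega. \tag{1}$$

### 1.2. Functoriality

A *prequantized proper quasi-symplectic groupoid* consists of a proper Lie groupoid $\mathcal G\rightrightarrows X$, a central extension $S^1\to R\to\mathcal G$, and a multiplicative connection form $\theta$ on $R$. We require that $d\theta$ pair each isotropy algebra $\mathfrak g_x$ perfectly with the normal space to the orbit of $x$.

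Every integral proper quasi-symplectic groupoid can be put in this form [LGX]: pass to a Morita equivalent groupoid on which the 3-form is exact, and absorb a primitive. The pair $(R,\theta)$ is the degree-three analogue, on the stack $[X/\mathcal G]$, of the differential cocycles of [LM1]. We write $B=X/\mathcal G$ for the orbit space, and $\overline{\mathcal G}$ for $\mathcal G$ with the opposite extension.

A *Hamiltonian space* is a prequantized $\mathcal G$-orbifold $\mu:M\to X$ with a unitary action of $R$ on $E$, the circle acting by scalars, such that
$$\mathrm{act}^*\nabla=\mathrm{pr}^*\nabla+i\theta\ \text{ on }R\times_XM,\qquad \ker\omega\cap\ker d\mu=0. \tag{2}$$
It is *proper* if $M/\mathcal G\to B$ is proper. Its *support* is its image in $B$.

A *Bohr–Sommerfeld state* is an isomorphism class of pairs $\lambda=(x,V)$. Here $V$ is an irreducible representation of the compact isotropy group $R_x$, whose Lie algebra acts by the scalar $i\theta|_{R_x}$. These states form a set $\mathrm{BS}(\mathcal G)$, and $\lambda^*=(x,V^*)$ is a state of $\overline{\mathcal G}$.

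For proper $M$, the reduced space $M_\lambda$ is $\mu^{-1}(x)/\mathcal G_x$ with the bundle $E\otimes V^*$. If $\mathcal G_x$ acts locally freely on $\mu^{-1}(x)$, this is a compact prequantized symplectic orbifold. In §5.3 we define the integer $Q(M_\lambda)$ in general, extending the definition of Meinrenken and Sjamaar [MS].

A *correspondence* $M:\mathcal G_0\to\mathcal G_1$ is a Hamiltonian $\mathcal G_1\times\overline{\mathcal G}_0$-space whose orbit space is proper over $B_0$. The identity correspondence is $\mathcal G$ itself, with the line bundle associated to $R$. If $N:\mathcal G_1\to\mathcal G_2$ and the two maps to $X_1$ are transverse, the *composite* is the reduction
$$N\circ M=(N\times_{X_1}M)/\mathcal G_1,$$
with the tensor product bundle. Define
$$\mathbf Q(M):\mathbb Z[\mathrm{BS}(\mathcal G_0)]\to\mathbb Z[\mathrm{BS}(\mathcal G_1)],\qquad \alpha\mapsto\sum_\lambda Q(M_{(\lambda,\alpha^*)})\,\lambda .$$

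**Theorem A.** *For all prequantized proper quasi-symplectic groupoids and all transversely composable correspondences,*
$$\mathbf Q(N\circ M)=\mathbf Q(N)\,\mathbf Q(M),\qquad \mathbf Q(\mathrm{id})=\mathrm{id}.$$
*In particular, if $\mathcal G_0$ and $\mathcal G_2$ are points, then*
$$Q\big((N\times_XM)/\mathcal G\big)=\sum_{\lambda\in\mathrm{BS}(\mathcal G)}Q(N_{\lambda^*})\,Q(M_\lambda). \tag{3}$$

To our knowledge, the principal previously known cases are the following.

* For $[\mathfrak k^*/K]$ with $K$ compact and connected, this is the Guillemin–Sternberg conjecture [GS]. It was proved by Meinrenken [Me1] and Meinrenken–Sjamaar [MS], with other proofs in [TZ, Pa1]. Ma–Zhang [MaZ] and Paradan [Pa2] treated proper moment maps.
* For $[K/K]$ with $K$ connected and simply connected, it is the Verlinde factorization theorem of Meinrenken–Woodward [MW]; see also [Me2].
* For Lagrangian fibrations, it counts Bohr–Sommerfeld fibres. This was known without singular fibres [An, HKY], and with toric singularities in dimension four [FFY].

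Safronov [Sa] proves a different, algebraic form of $[Q,R]=0$ for stacks equipped with polarizations.

Theorem A requires no polarization, global group action or connectedness of isotropy groups, and no high tensor powers. It applies, for example, to Poisson manifolds of compact type [CFM] and to group-valued moment maps [AMM] for arbitrary compact Lie groups.

### 1.3. Noncompact groups

Let a Lie group $G$ act properly and cocompactly on a prequantized symplectic manifold $M$. Then $D$ is Fredholm on invariant sections [MZ, §2]; call its index $Q(M)^G$.

Hochs and Landsman [HL, Conjecture 1.1] conjectured that
$$Q(M)^G=Q(M/\!/G) \tag{4}$$
when $G$ is unimodular and $0$ is a regular value of $\mu$. They define the left side by the assembly map, and Bunke's appendix to [MZ] identifies it with $Q(M)^G$. They explicitly include the case of an empty reduced space.

They proved (4) for groups with a cocompact discrete normal subgroup, under a freeness assumption. Mathai and Zhang [MZ] proved it when $\mathfrak g$ has an $\mathrm{Ad}(G)$-invariant positive definite inner product, and in general for sufficiently high powers of the line bundle. Hochs and Song [HS] obtained an exact $\mathrm{Spin}^c$ formula of a different shape for reductive groups.

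**Theorem B.** *Let $G$ be any Lie group acting as above, with $0$ a regular value of $\mu$.*

1. *If $M/\!/G\neq\emptyset$, then (4) holds.*
2. *If $\mathfrak g/\mathrm{rad}\,\mathfrak g$ is compact, then (4) holds whether or not $M/\!/G$ is empty.*
3. *For $G=SL_2(\mathbb R)$ there is an example with $M/\!/G=\emptyset$ and $Q(M)^G=-1$.*

### 1.4. Methods

There are two new ingredients. The first is a pointwise estimate for the Tian–Zhang deformation by an *arbitrary* equivariant map $M\to\mathfrak g$ (Lemma 2.1). The lack of such an estimate is the obstacle identified in [MZ, Remark 3.3].

The second is an inclusion–exclusion formula for *overlapping* symplectic cuts (Lemma 6.1). The cutting proofs in [Me1, MW] subdivide a Weyl chamber or alcove. A general orbit space $B$ has no such global convex model, and overlapping cuts do not need one.

## 2. Localization

In this section, either $G$ acts properly and cocompactly on a manifold, or $G$ is compact and $M$ is a compact orbifold. In the second case everything is equivariant for any commuting action of a compact group $H$.

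Fix a compactly supported smooth $f\geq0$ that equals $1$ on a set meeting every orbit. Give invariant sections the norm $\|fs\|_{L^2}$. On this Hilbert space, $D$ differs by a bounded operator from an odd self-adjoint operator with compact resolvent [MZ, §2]. Bounded terms independent of the parameter $T$ below will not matter, and we suppress this one.

### 2.1. The estimate

Let $\Phi:M\to\mathfrak g$ be smooth and equivariant. Put
$$v(x)=\Phi(x)_M(x),\qquad D_T=D+iT\,c(v),$$
where $c$ is Clifford multiplication, with $c(w)^2=-|w|^2$.

An element $\beta\in\mathfrak g_x$ acts on $T_xM$ by a skew operator commuting with $J$, which we also call $\beta$. It preserves the tangent space $\mathfrak q$ to the orbit. The symmetric operator $J\beta$ is the Hessian of $\langle\mu,\beta\rangle$. Write $\|\cdot\|_1$ for the trace norm, and $\operatorname{tr}^-$ for the sum of the absolute values of the negative eigenvalues. Define
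$$\kappa(x,\beta)=2\langle\mu(x),\beta\rangle+\operatorname{tr}^-(J\beta)-\|\beta|_{\mathfrak q}\|_1 .$$

**Lemma 2.1.** *Let $\Sigma\subset M$ be closed and invariant. Suppose that $\kappa(x,\Phi(x))>0$ at every zero $x\in\Sigma$ of $v$. Then there are $\epsilon,c_0>0$ such that*
$$\|D_Ts\|^2\geq(\epsilon T-c_0)\|s\|^2 \tag{5}$$
*for all $T\geq0$ and all invariant $s$ supported in $\Sigma$.*

*Proof.* We have
$$D_T^2=D^2+T^2|v|^2+iT\sum_jc(e_j)c(\nabla_{e_j}v)-2iT\nabla_v .$$
Let $\sigma=\chi s$, with $s$ invariant and $\chi$ real and compactly supported. By (1),
$$\nabla_v\sigma=v(\chi)s+(i\langle\mu,\Phi\rangle+\Phi^S)\sigma .$$
Here $\Phi^S$ is an endomorphism of $S=\Lambda^{0,*}T^*M$, which at a zero of $v$ is the action of $\Phi(x)$ on $S_x$. The term $v(\chi)s$ contributes nothing to $\mathrm{Re}\langle D_T^2\sigma,\sigma\rangle$. The Lichnerowicz formula therefore gives, in ordinary $L^2$ norms,
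$$\|D_T\sigma\|^2\geq\|\nabla\sigma\|^2+T^2\||v|\sigma\|^2+T\langle\Theta\sigma,\sigma\rangle-c_1\|\sigma\|^2, \tag{6}$$
where $\Theta$ is the Hermitian part of $i\sum c(e_j)c(\nabla_{e_j}v)-2i\Phi^S+2\langle\mu,\Phi\rangle$.

Let $x$ be a zero of $v$, and put $\beta=\Phi(x)$ and $A=(\nabla v)_x$. Near $x$ choose a field $O$ of orthogonal endomorphisms with $\operatorname{tr}(O_xA)=\|A\|_1$. Integration by parts, in an orbifold chart if necessary, gives
$$\|\nabla\sigma\|^2+T^2\||v|\sigma\|^2\geq T\int\operatorname{div}(Ov)|\sigma|^2, \tag{7}$$
and $\operatorname{div}(Ov)(x)=\|A\|_1$. We claim that
$$\|A\|_1+\Theta_x\geq\kappa(x,\beta). \tag{8}$$

A check on each complex eigenline of $\beta$ shows that
$$-2i\Phi^S_x=-\tfrac i2\sum c(e_j)c(\beta e_j)-\tfrac12\operatorname{tr}(J\beta).$$
Every skew operator $F$ satisfies $i\sum c(e_j)c(Fe_j)\geq-\|F\|_1$. With $F=A-A^*-\beta$ we obtain
$$\Theta_x\geq2\langle\mu(x),\beta\rangle-\tfrac12\|F\|_1-\tfrac12\operatorname{tr}(J\beta). \tag{9}$$

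Since $v$ is invariant, $A$ kills $\mathfrak q$ and commutes with $\beta$. Differentiating the definition of $v$ shows that $A-\beta$ takes values in $\mathfrak q$. Thus, with $\mathfrak w=\mathfrak q^\perp$,
$$A=\begin{pmatrix}0&C\\0&\beta_{\mathfrak w}\end{pmatrix},\qquad F=\begin{pmatrix}-\beta_{\mathfrak q}&C\\-C^*&\beta_{\mathfrak w}\end{pmatrix},\qquad C\beta_{\mathfrak w}=\beta_{\mathfrak q}C .$$
Consequently $F^*F$ is block diagonal, with blocks $CC^*-\beta_{\mathfrak q}^2$ and $C^*C-\beta_{\mathfrak w}^2$. The second is also the only nonzero block of $A^*A$. Hence
$$\begin{aligned}\|A\|_1-\tfrac12\|F\|_1&=\tfrac12\operatorname{tr}\sqrt{C^*C-\beta_{\mathfrak w}^2}-\tfrac12\operatorname{tr}\sqrt{CC^*-\beta_{\mathfrak q}^2}\\&=\tfrac12\|\beta_{\mathfrak w}\|_1-\tfrac12\|\beta_{\mathfrak q}\|_1 .\end{aligned}$$
For the last equality, the polar decomposition of $C$ gives an isometry $(\ker C)^\perp\to(\ker C^*)^\perp$. It intertwines $\beta$ and carries $C^*C$ to $CC^*$, so these subspaces cancel in both differences. The uncontrolled term $C$, which contains the derivative of $\Phi$, has dropped out.

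Combining this with (9) and $\tfrac12(\|\beta\|_1-\operatorname{tr}J\beta)=\operatorname{tr}^-(J\beta)$ proves (8).

By (6)–(8), we have $\|D_T\sigma\|^2\geq(\epsilon T-c_2)\|\sigma\|^2$ for $\sigma$ supported near a zero of $v$ in $\Sigma$. Near any other point the same follows from the $T^2$ term of (6). Take a sufficiently fine finite partition $\sum\chi_a^2=1$ near $\Sigma\cap\operatorname{supp}f$, and sum these estimates for $\sigma=\chi_afs$. The commutators $[D_T,\chi_af]$ do not depend on $T$, so (5) follows. ∎

**Lemma 2.2.** *Let $\beta\in\mathfrak g_x$ satisfy $\langle\mu(x),[\xi,[\xi,\beta]]\rangle\leq0$ for all $\xi\in\mathfrak g$. If $V\subset T_xM$ contains $\mathfrak q$ and is invariant under $\beta$ and $J$, then $\operatorname{tr}^-(J\beta|_V)\geq\|\beta|_{\mathfrak q}\|_1$.*

*Proof.* The hypothesis says that the Hessian $J\beta$ is negative semidefinite on $\mathfrak q$. For $b>0$, let $V_b\subset V$ be the $b^2$-eigenspace of $-\beta^2$. There $J\beta$ has eigenvalues $\pm b$. The space $\mathfrak q\cap V_b$ meets the positive eigenspace trivially, so its dimension is at most that of the negative one. Multiply by $b$ and sum. ∎

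### 2.2. The zero level

Put $Z=\mu^{-1}(0)$. Call $\Phi$ *localizing* if $\kappa(x,\Phi(x))>0$ at every zero of $v$ outside $Z$. The next lemma follows the scheme of [TZ].

**Lemma 2.3.** *Suppose that $\Phi$ is localizing.*

(a) *$Q(M)^G$ depends only on the germ of $(M,E,\Phi)$ along $Z$, and vanishes if $Z=\emptyset$.*

(b) *If $0$ is a regular value and $\Phi$ is dual to $\mu$ for an invariant metric on the bundle $M\times\mathfrak g$, then $Q(M)^G=Q(M/\!/G)$.*

*Proof.* (a) If $Z=\emptyset$, then (5) makes $D_T$ invertible for large $T$.

In general, let $D_T'$ be a second family that satisfies (5) away from $Z$. Suppose it is identified isometrically with $D_T$ near $Z$, up to a bounded term independent of $T$. Let $\psi$ be an invariant cutoff supported in that neighbourhood and equal to $1$ near $Z$. Reverse the grading on the second Hilbert space and consider the odd operator
$$\mathbb D=\begin{pmatrix}D_T&m\psi\\m\psi&-D_T'\end{pmatrix}.$$
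Its index is the difference of the two indices. The off-diagonal entries of $\mathbb D^2$ are $O(m)$, uniformly in $T$. Applying (5) to $(1-\psi)s$ shows that the diagonal entries are at least $m^2/2$ once $T$ is large in terms of $m$. Thus $\mathbb D$ is invertible for suitable $m$ and $T$.

(b) Choose an equivariant retraction $r$ onto $Z$. The map $(r,\mu)$ identifies a neighbourhood of $Z$, on which $G$ acts locally freely, with a neighbourhood of $Z\times0$ in $Z\times\mathfrak g^*$. Its quotient is open in the Euclidean orbibundle $\mathcal N=Z\times_G\mathfrak g^*$ over $M_0=M/\!/G$.

Along $Z$, the symplectic bundle $TM$ is $TM_0\oplus\mathfrak g\oplus\mathfrak g^*$. Inside this neighbourhood, deform the Hermitian structure, the connections and the metric on $M\times\mathfrak g$ to product form near $Z$. This changes neither the index nor the zeros of $v$, so (5) persists away from $Z$.

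On invariant sections, derivatives along orbits have order zero. Near $Z$, therefore, $D_T$ agrees up to a bounded term independent of $T$ with the graded sum of the horizontal Dirac operator on $\mathcal N$ and the fibrewise operator
$$i\sum_j\big(\varepsilon_j(\partial_j+Ty_j)+\iota_j(\partial_j-Ty_j)\big).$$
Here $y_j$ are orthonormal fibre coordinates, and $\varepsilon_j,\iota_j$ are exterior and interior multiplication on $\Lambda\mathcal N_{\mathbb C}$. Multiplication by a positive function matches the two norms.

The two summands anticommute. The square of the fibrewise one is
$$-\sum\partial_j^2+T^2|y|^2+T(2\deg-\dim G),$$
whose kernel is spanned by the orthogonally invariant Gaussian in degree zero. So the model operator on all of $\mathcal N$ has compact resolvent, satisfies (5) away from the zero section, and has index $Q(M_0)$. Apply the argument of (a). ∎

### 2.3. Compact groups

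Let $K$ be compact, possibly disconnected. Let $u\in\mathfrak k^*$, and let $V$ be an irreducible representation of $K_u$ on which $\mathfrak k_u$ acts by $iu$. Then $K\times_{K_u}V$ prequantizes the orbit $Ku$; denote its quantization by $\pi_{u,V}$. By Borel–Weil–Bott and Clifford theory, $(u,V)\mapsto\pi_{u,V}$ is a bijection from conjugacy classes of such pairs to irreducible representations of $K$ (see [DK, Ch. 4]).

We record the compact theorem of [Me1, MS, TZ, Pa1] in the generality we need.

**Corollary 2.4.** *Let $M$ be a compact prequantized symplectic $K\times H$-orbifold, and let $\mu$ be its $K$-moment map.*

(a) *If $0$ is a regular value, then $Q(M)^K=Q(M/\!/K)$ as virtual $H$-modules.*

(b) *The multiplicity space $[Q(M):\pi_{u,V}]$ depends only on the germ of $M$ along $\mu^{-1}(Ku)$, and vanishes if that set is empty.*

*Proof.* Take $\Phi$ dual to $\mu$ for an invariant inner product on $\mathfrak k$. At a zero of $v$ we have $\langle\mu,[\xi,[\xi,\beta]]\rangle=-|[\xi,\beta]|^2$. Lemma 2.2 gives $\kappa\geq2|\mu|^2$, so $\Phi$ is localizing. Apply Lemma 2.3 to $M$ and to $M\times\overline{Ku}$. ∎

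## 3. Proof of Theorem B

Part (1) follows from part (2) and the next proposition.

**Proposition 3.1.** *If $0$ is a regular value and $Z\neq\emptyset$, then $\mathfrak s=\mathfrak g/\mathrm{rad}\,\mathfrak g$ is compact.*

*Proof.* Identify $\mathfrak s^*\subset\mathfrak g^*$ with $\mathfrak s$ by the Killing form $\mathsf B$, which is $G$-invariant. The image of $\mu$ contains a neighbourhood of $0$. If $\mathfrak s$ is noncompact, $\mathsf B(\mu,\mu)$ therefore takes positive values on the closed invariant set $\mu^{-1}(\mathfrak s^*)$. By cocompactness it has a positive maximum there, at some point $x$.

The group $G_x$ is compact, so $\mathsf B$ is negative definite on the image of $\mathfrak g_x$ in $\mathfrak s$. Write $\mu(x)=\eta_1+\eta_2$, with $\eta_1$ in that image and $\eta_2$ orthogonal to it. Then $\mathsf B(\eta_2,\eta_2)>0$. Moreover, $\eta_2$ lies in the space $L$ of $G_x$-fixed covectors annihilating $\mathfrak g_x$.

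Near $x$, the map $\mu$ sends the fixed manifold $M^{G_x}$ into $\mu(x)+L$. It is a submersion there, because $\operatorname{im}d\mu_x$ is the annihilator of $\mathfrak g_x$ and taking $G_x$-invariants is exact. Hence $\eta_1+(1+\tau)\eta_2\in\mu(M)\cap\mathfrak s^*$ for small $\tau>0$. This contradicts maximality. ∎

### Proof of part (2)

Let $\mathfrak n$ be the largest nilpotent ideal of $\mathfrak g$. Since $[\mathfrak g,\mathrm{rad}\,\mathfrak g]\subset\mathfrak n$, we have
$$\mathfrak l:=\mathfrak g/\mathfrak n=\mathfrak z\oplus\mathfrak c,$$
with $\mathfrak z$ central and $\mathfrak c$ compact semisimple. We use two facts.

* Every element of $\mathfrak g_x\cap\mathfrak n$ is central in $\mathfrak g$, since its adjoint action is both semisimple and nilpotent.
* Let $\nu(\xi)$ be the sum of the moduli of the eigenvalues of $\operatorname{ad}\xi$. This continuous function depends only on $\xi$ modulo $\mathfrak n$, because $\mathfrak n$ acts trivially on the composition factors of the adjoint representation. For $\beta\in\mathfrak g_x$ we have $\|\beta|_{\mathfrak q}\|_1\leq\nu(\beta)$, with equality if $[\beta,\mathfrak g_x]=0$.

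By properness, we can choose invariant metrics on the bundles $M\times\mathfrak n$ and $M\times\mathfrak z$, and an equivariant splitting $\varsigma:M\times\mathfrak l\to M\times\mathfrak g$. On $\mathfrak c$ use minus the Killing form. Put
$$\Phi'=(\mu|_{\mathfrak n})^\sharp,\qquad\Phi''=\varsigma\big((\varsigma^*\mu)^\sharp\big),\qquad\Phi_k=k\Phi'+\Phi''.$$
Each $\Phi_k$ is dual to $\mu$ for an invariant bundle metric. By Lemma 2.3, it suffices to show that $\Phi_k$ is localizing for large $k$.

Suppose not. Along a sequence $k\to\infty$ there are points $x_k\notin Z$ with
$$\beta_k=\Phi_k(x_k)\in\mathfrak g_{x_k},\qquad\kappa(x_k,\beta_k)\leq0.$$
Use cocompactness, the slice theorem, and the finiteness of orbit types in a slice. After translating and passing to a subsequence, we may assume that $x_k\to x$ and that $\mathfrak g_{x_k}=\mathfrak h$ is a fixed subalgebra of $\mathfrak g_x$. It is nonzero because $\beta_k\neq0$. The action is locally free on $Z$, so $\mu(x)\neq0$.

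Evaluating at $x_k$, we have
$$0\geq2k\,\big|\mu|_{\mathfrak n}\big|^2+2\langle\mu,\Phi''\rangle+\operatorname{tr}^-(J\beta_k)-\nu(\Phi''). \tag{10}$$
The first three terms are nonnegative and the last is bounded. Hence $\mu(x)|_{\mathfrak n}=0$, so $\mu(x)$ is a nonzero element of $\mathfrak l^*$.

Put $\mathfrak h_0=\mathfrak h\cap\mathfrak n$, and choose a complement $\mathfrak h_1$ in $\mathfrak h$. Let $\gamma_k$ be the $\mathfrak h_1$-component of $\beta_k$. Then $\gamma_k\equiv\Phi''(x_k)$ modulo $\mathfrak n$, and $\mathfrak h_1$ injects into $\mathfrak l$. So $\gamma_k$ converges to some $\gamma\in\mathfrak h_1$ with $\gamma\equiv\Phi''(x)$ modulo $\mathfrak n$.

The spaces $V_k=(T_{x_k}M)^{\mathfrak h_0}$ are tangent to the fixed manifold of $\mathfrak h_0$, and so converge to $V=(T_xM)^{\mathfrak h_0}$. Since $\mathfrak h_0$ is central, $V\supset\mathfrak q$, and $\beta_k$ preserves $V_k$ and acts there as $\gamma_k$. Passing to the limit in (10) gives
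$$0\geq2\langle\mu(x),\Phi''(x)\rangle+\operatorname{tr}^-(J\gamma|_V)-\nu(\gamma). \tag{11}$$

The image $\bar\gamma\in\mathfrak l$ is $G_x$-fixed, so $[\gamma,\mathfrak g_x]\subset\mathfrak g_x\cap\mathfrak n$ is central. As $\operatorname{ad}\gamma$ is semisimple, $[\gamma,\mathfrak g_x]=0$. Thus $\nu(\gamma)=\|\gamma|_{\mathfrak q}\|_1$.

Also, $\bar\gamma$ is dual to $\mu(x)$ for an $\operatorname{ad}$-invariant inner product on $\mathfrak l$. Therefore
$$\langle\mu(x),[\xi,[\xi,\gamma]]\rangle=-|[\bar\xi,\bar\gamma]|^2\leq0 .$$
By Lemma 2.2, the right side of (11) is at least $2|\bar\gamma|^2>0$. This is a contradiction. ∎

### Proof of part (3)

Let $M$ be the hyperbolic plane. Its canonical bundle $K_M$ prequantizes the area form, equivariantly for $SL_2(\mathbb R)$. The action is proper and transitive.

The isotropy circle acts with nonzero weight on the fibre of $K_M$. Hence $\mu$ never vanishes and $K_M$ has no nonzero invariant section. On the other hand, the invariant sections of $\Lambda^{0,1}T^*M\otimes K_M$ form the line spanned by the area form. So $Q(M)^G=-1$, while $M/\!/G=\emptyset$. ∎

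## 4. Charts

We now turn to Theorem A. Write $s,t$ for source and target. Fix $x\in X$, and put $K=\mathcal G_x$ and $\tilde K=R_x$. Let $\tilde{\mathfrak k}^*_1$ be the affine space of covectors equal to $1$ on the generator of the central circle. The following is a prequantized version of Zung's normal form [Zu].

**Lemma 4.1.** *There are a slice $U$ through $x$, an identification of $U$ with an invariant open subset of $\tilde{\mathfrak k}_1^*$, and a form $a\in\Omega^1(U)$, such that $R|_U=\tilde K\ltimes U$ and*
$$\theta=\langle u,k^{-1}dk\rangle+t^*a-s^*a .$$

*Proof.* By the linearization theorem for proper groupoids [Zu, CS], there is a slice with $\mathcal G|_U=K\ltimes U$, where $U$ is a ball in the normal representation. Parallel transport along the paths $\tau\mapsto(k,\tau u)$ identifies $R|_U$ with $\tilde K\times U$. This respects multiplication because $\theta$ is multiplicative.

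Let $\alpha_k$ be the restriction of $\theta$ to $\{k\}\times U$. Multiplicativity gives $\alpha_{kl}=l^*\alpha_k+\alpha_l$. Averaging over $k$ gives $\alpha_l=l^*a-a$, where $a=-\int\alpha_k\,dk$.

The multiplicative form $\theta-t^*a+s^*a$ vanishes on each $\{k\}\times U$. It therefore equals $\langle\phi(u),k^{-1}dk\rangle$ for an equivariant map $\phi:U\to\tilde{\mathfrak k}_1^*$. Up to sign, $d\theta$ pairs $\xi\in\mathfrak k$ and $w\in T_xU$ to $\langle d\phi(w),\xi\rangle$. So $d\phi_x$ is an isomorphism. Shrink $U$ and use $\phi$ as a coordinate. ∎

We call these data a *chart at $x$*. Products of charts are charts.

Let $M$ be a Hamiltonian space. The map $\mu$ is transverse to $U$, so $M_U=\mu^{-1}(U)$ is an orbifold. Give it the connection $\nabla-i\mu^*a$. By (2), this connection is $\tilde K$-invariant and has moment map $\mu$ in the sense of (1).

The nondegeneracy condition in (2) says exactly that $M_U$ is symplectic. Indeed, a vector in the kernel of its form lies in $\ker d\mu$ by (1). By the curvature of (2), vectors in $\ker d\mu$ are $\omega$-orthogonal to the $\mathcal G$-orbits. These orbits and $M_U$ together span $TM$. The kernel of the form on $M_U$ is thus $\ker\omega\cap\ker d\mu$.

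Bundles with connection descend along surjective submersions. Hence $M\mapsto M_U$ is an equivalence between the following two kinds of object (compare [Xu, LGX]):

* Hamiltonian $\mathcal G$-spaces supported in $U/K$;
* prequantized symplectic $\tilde K$-orbifolds with moment image in $U$, on which the central circle acts trivially on the base and by scalars on $E$.

The inverse is induction, $M_U\mapsto(s^{-1}(U)\times_UM_U)/K$. We note three consequences.

**Composition.** Over $U/K$, the composite $N\circ M$ is the ordinary quotient $(N_U\times M_U)/\!/K$, since the two corrections by $a$ cancel. Transversality means that $0$ is a regular value. In particular, transverse composites are again correspondences.

**States.** The form $t^*a-s^*a$ vanishes on isotropy groups. So the Bohr–Sommerfeld states over $U/K$ correspond bijectively to the irreducible representations $\pi_{u,V}$ of $\tilde K$ with $u\in U$. Only finitely many states lie over a compact subset of $B$.

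**Cross-sections.** For $u\in U$, a small invariant neighbourhood $U'$ of $u$ in $u+\mathfrak k_u^*$ is a chart at $u$. The space $M_{U'}$ is the usual symplectic cross-section of $M_U$.

## 5. Cuts and reduced spaces

We adapt Lerman's symplectic cut [Le], in Woodward's nonabelian form [Wo], to disconnected groups.

### 5.1. Cells

Fix a chart $U$. Let $\mathfrak t$ be the Lie algebra of a maximal torus of $\tilde K$, and let $W$ be the finite group through which its normalizer acts on $\mathfrak t$. Put $\mathfrak a=\mathfrak t^*\cap\tilde{\mathfrak k}_1^*$, so that $U/K=(U\cap\mathfrak a)/W$.

A *cell* is a compact polytope
$$P=\{u\in\mathfrak a:\langle u,\xi\rangle\geq0\text{ for all }\xi\in\Xi\}\subset U,$$
together with a finite $W$-invariant set $\Xi\subset\mathfrak t$ of cocharacters, subject to the following condition:

> For each $u\in P$, the set $\Xi_u=\{\xi\in\Xi:\langle u,\xi\rangle=0\}$ contains at most one element of each $W$-orbit.

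We identify $P$ with its image in $B$, and write $P^\circ$ for the part where all the inequalities are strict.

The condition forces $W_u$ to fix each $\xi\in\Xi_u$, so these cocharacters are central in $\tilde K_u$. The functions $\langle\cdot,\xi\rangle$ on the cross-section at $u$ therefore extend to smooth invariant functions near the orbit of $u$. They pull back to any Hamiltonian space, and also to any composite taken over $\mathcal G$. We call $P$ *transverse* to such a space if, over every $u\in P$, these functions have independent differentials.

**Lemma 5.1.** *The centre of a chart lies in the interior of arbitrarily small cells. An arbitrarily small displacement of the facets makes a cell transverse to any finite list of spaces proper over $B$.*

*Proof.* Take a rational $W$-invariant polytope around $0$ in $\mathfrak t/\mathrm{Lie}(S^1)$. Pull the barycentres of its proper faces radially outwards, in order of decreasing dimension, by successively smaller rational amounts. The result is a rational invariant polytope whose boundary is combinatorially the barycentric subdivision. Distinct vertices of a proper face come from faces of different dimensions, and so are not $W$-conjugate.

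A small multiple of the polar polytope, translated to the centre of the chart, therefore satisfies the condition on $\Xi_u$. Its inequalities have rational linear parts. The condition survives small $W$-invariant changes of their constant terms.

By Sard's theorem, applied to each subset of $\Xi/W$, almost every such change gives transversality. By properness, transversality is an open condition. So we may take the constants rational. Clearing denominators turns the inequalities into cocharacters. ∎

### 5.2. Cuts

Let $P$ be transverse to $M$. For $u\in P$ and a small cross-section $U'$ at $u$, form
$$\Big\{(m,z)\in M_{U'}\times\mathbb C^{\Xi_u}:\ \langle\mu(m),\xi\rangle=\tfrac12|z_\xi|^2\ \text{ for }\xi\in\Xi_u\Big\}\Big/(S^1)^{\Xi_u}.$$
The torus acts on $(M_{U'},E)$ through the central cocharacters in $\Xi_u$. It acts in the standard way on $\mathbb C^{\Xi_u}$ and its prequantum bundle. This is a regular symplectic quotient, and hence a prequantized $\tilde K_u$-orbifold with moment map $\mu$. Induce it to $\mathcal G$.

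Where an inequality is strict, we remove the corresponding circle by requiring $z_\xi>0$. This preserves connections, because the standard connection form on $\mathbb C$ vanishes on the real axis. These canonical identifications glue the local models into a Hamiltonian space $M_P$, with the following properties.

**(C1)** The support of $M_P$ is the intersection of $P$ with the support of $M$. If $M$ is proper, then $M_P/\mathcal G$ is compact.

**(C2)** $M_P=M$ over $P^\circ$. The construction is local over $B$ and functorial for isomorphisms. Commuting actions of other groups or groupoids are inherited.

**(C3)** If $N$ is transverse to $M$ and $P$ is also transverse to $N\circ M$, then $N$ is transverse to $M_P$, and $N\circ M_P$ is the cut of $N\circ M$.

Property (C3) is reduction in stages, in charts. It holds whether $P$ lies in the orbit space of the middle groupoid or of an outer one, and likewise with the roles of $M$ and $N$ exchanged.

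### 5.3. The numbers $Q(M_\lambda)$

Let $M$ be proper and let $\lambda=(x,V)$. Choose a chart $U$ at $x$. Choose a compact prequantized symplectic $\tilde K$-orbifold $\widehat M$ that is isomorphic to $M_U$ over a neighbourhood of $x$; a small cut is one such. Define
$$Q(M_\lambda)=[Q(\widehat M):V].$$
If a compact group $H$ also acts on $M$, we make these choices equivariantly and obtain a virtual $H$-module.

By Corollary 2.4(b), this does not depend on $\widehat M$, and it vanishes off the support of $M$. By Corollary 2.4(a), applied to the $K$-equivariant bundle $E\otimes V^*$, it is the index on $\mu^{-1}(x)/K$ when the action there is locally free. For connected $K$ and a line bundle $E$, it is the Riemann–Roch number of the singular quotient, by [MS].

**Lemma 5.2.** *$Q(M_\lambda)$ does not depend on the chart. Moreover, let $U$ be any chart and $(u,V)$ a state with $u\in U$. If a compact $\widehat M$ agrees with $M_U$ over a neighbourhood of $Ku$, then*
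$$Q(M_{(u,V)})=[Q(\widehat M):\pi_{u,V}].$$

*Proof.* Let $U,U'$ be charts at points $x,x'$ of the same orbit. Identify the isotropy groups by an arrow of $R$. Restrict the identity correspondence to $U'\times U$. This gives a prequantized symplectic $\tilde K\times\tilde K$-manifold
$$F=t^{-1}(U')\cap s^{-1}(U)$$
of dimension $2\dim K$, and $M_{U'}=(F\times M_U)/\!/K$ near $x'$.

The fibre of $F$ over $(x',x)$ is a single orbit isomorphic to $K$. The moment map is constant on it, so it is Lagrangian. By the equivariant Lagrangian neighbourhood theorem, the germ of $F$ along it is isomorphic to the germ obtained when $U'=U$.

Over this orbit the equivariant line bundles agree, and so do their connections, by (1). Radial parallel transport extends this isomorphism to a neighbourhood. When $U'=U$, reduction against $F$ returns $M_U$. Hence the germs of $M_U$ and $M_{U'}$ are isomorphic, which proves the first claim.

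For the second claim, take a cross-section $U'$ at $u$ containing no other Bohr–Sommerfeld point. Let $Y$ be a small cut of $M_{U'}$ around $u$. By Corollary 2.4(b),
$$Q(Y)=\sum_{V'}Q(M_{(u,V')})\,V',$$
where the sum is over the states at $u$. The same corollary lets us replace $\widehat M$ by $\tilde K\times_{\tilde K_u}Y$.

For small $U'$, the symplectic form of this space tames the sum of the complex structure of the orbit $Ku$ and a compatible structure on $Y$. Its Dirac operator is thus homotopic to the graded sum of the base and fibre operators, which anticommute. Taking the fibrewise kernel first gives the index $\sum_{V'}Q(M_{(u,V')})\,\pi_{u,V'}$. ∎

## 6. Proof of Theorem A

We first prove an equivariant form of (3). Let $M$ be a Hamiltonian $\mathcal G$-space with compact orbit space. Let $N$ be a proper Hamiltonian $\overline{\mathcal G}$-space transverse to it. Allow commuting actions of compact groups $H$ on $M$ and $H'$ on $N$. We claim that
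$$Q(N\circ M)=\sum_\lambda Q(N_{\lambda^*})\otimes Q(M_\lambda) \tag{12}$$
as virtual $H'\times H$-modules.

### Step 1: small support

Suppose that $M$ is supported in the interior of a cell in a chart $U$. Perturb this cell and cut $N$ by it. By (C2), this changes neither side of (12). Now $M_U$ and $N_U$ are both compact. Corollary 2.4(a) and Schur's lemma give
$$Q(N\circ M)=\big(Q(N_U)\otimes Q(M_U)\big)^K=\sum_\pi[Q(N_U):\pi^*]\otimes[Q(M_U):\pi].$$
By Corollary 2.4(b), only the $\pi_{u,V}$ with $u\in U$ contribute. Lemma 5.2 turns this sum into the right side of (12).

### Step 2: inclusion–exclusion

Cover the support of $M$ by the interiors of cells $P_1,\dots,P_n$, each contained in the interior of a larger cell. They may belong to different charts.

For $I\subset\{1,\dots,n\}$, let $M_I$ be obtained by cutting $M$ by the cells $P_i$ with $i\in I$, in increasing order. Put $Y_I=N\circ M_I$. To make these spaces well defined, perturb the cells in turn so that $P_i$ is transverse to all $M_I$ and $Y_I$ with $I\subset\{1,\dots,i-1\}$. The interiors still cover the support.

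By (C1) and (C3), each $Y_I$ is a compact symplectic orbifold mapping to $B$. By (C2), there are mutually compatible identifications
$$M_{I\cup\{i\}}=M_I,\qquad Y_{I\cup\{i\}}=Y_I\qquad\text{over }P_i^\circ. \tag{13}$$

**Lemma 6.1.** $\displaystyle\sum_I(-1)^{|I|}Q(Y_I)=0$.

*Proof.* Choose smooth invariant functions $\psi_i$ on $X$, supported over $P_i^\circ$, with $\sum\psi_i^2=1$ over the support of $M$.

We first make the metrics compatible. Take a smooth partition of unity $\rho_a$ on $B$ so fine that $\operatorname{supp}\rho_a\subset P_i^\circ$ whenever it meets $\operatorname{supp}\psi_i$. Put $S_a=\{i:\operatorname{supp}\rho_a\subset P_i^\circ\}$. Starting from arbitrary invariant metrics $g_I^0$ on $Y_I$, use (13) to define
$$g_I=\sum_a\rho_a\,g^0_{I\setminus S_a}.$$
Then $g_I=g_{I\cup\{i\}}$ near $\operatorname{supp}\psi_i$. Polar decomposition gives compatible almost complex structures with the same property, and hence Dirac operators $D_I$ with that property.

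Let
$$\mathcal H=\bigoplus_IL^2(Y_I,\Lambda^{0,*}T^*Y_I\otimes E),$$
graded by form degree plus $|I|$. The odd operator $\mathbb D=\bigoplus(-1)^{|I|}D_I$ has index $\sum(-1)^{|I|}Q(Y_I)$.

For $i\notin I$, let $\epsilon_i$ map the $I$-th summand to the $(I\cup\{i\})$-th by multiplication by $(-1)^{\#\{j\in I:j<i\}}\psi_i$, using (13). Let $\epsilon_i$ vanish on the other summands. Then
$$\epsilon_i\epsilon_j+\epsilon_j\epsilon_i=0,\qquad\epsilon_i\epsilon_j^*+\epsilon_j^*\epsilon_i=\delta_{ij}\psi_i^2 .$$
So $b=\sum(\epsilon_i+\epsilon_i^*)$ is odd and self-adjoint, with $b^2=1$. The operator $\mathbb Db+b\mathbb D$ has entries $\pm c(d\psi_i)$ and is bounded. Hence
$$(\mathbb D+mb)^2\geq m^2-Cm>0$$
for large $m$. Thus an equivariant bounded perturbation of $\mathbb D$ is invertible, and the index vanishes. ∎

Likewise, for every state $\lambda$,
$$\sum_I(-1)^{|I|}Q((M_I)_\lambda)=0 .$$
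Indeed, all terms vanish if $\lambda$ lies off the support of $M$. Otherwise $\lambda$ lies over some $P_i^\circ$, and the terms cancel in pairs by (13).

Step 1 proves (12) for each $M_I$ with $I\neq\emptyset$. The two alternating identities now give (12) for $M_\emptyset=M$.

### Step 3: general correspondences

Fix states $\alpha=(x_0,V_0)$ of $\mathcal G_0$ and $\gamma=(x_2,V_2)$ of $\mathcal G_2$. Restrict $M$ to a chart at $x_0$. Cut it by a small cell around $x_0$ that is transverse to $M$ and to $N\circ M$. The result $M'$ is a Hamiltonian $\mathcal G_1$-space with compact orbit space and a commuting action of $\tilde K_0$.

Restrict $N$ to a chart at $x_2$. Choose a small cell around $x_2$ that is transverse to $N\circ M'$, and transverse to $N$ over a compact neighbourhood of the support of $M'$. Restrict $\mathcal G_1$ to the interior of that neighbourhood and cut. This gives a proper Hamiltonian $\overline{\mathcal G}_1$-space $N'$ with a commuting action of $\tilde K_2$.

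By (C3), $N'$ is transverse to $M'$. The compact orbifold $N'\circ M'$ agrees, near $(x_2,x_0)$, with the restriction of $N\circ M$ to the product chart. Apply (12) to $N'$ and $M'$, and take the multiplicity of $V_2\otimes V_0^*$. By the definition in §5.3, this gives
$$Q\big((N\circ M)_{(\gamma,\alpha^*)}\big)=\sum_\lambda Q(N_{(\gamma,\lambda^*)})\,Q(M_{(\lambda,\alpha^*)}).$$
This is the composition law.

For the identity correspondence, the entries between states on different orbits vanish. For states at the same point $x$, reduce first by the right action at $V^*$. This reduction is regular and is a point. By the Peter–Weyl theorem, its quantization is the representation $V$ of the left copy of $\tilde K$. Corollary 2.4(a) gives $\mathbf Q(\mathrm{id})=\mathrm{id}$. ∎

## 7. Two consequences

Suppose that $d\theta$ is symplectic and that the source map is proper. Then $X$ is a Poisson manifold, and the orbits are compact symplectic manifolds. For $\lambda=(x,V)$, let $S_\lambda$ be the orbit of $x$, prequantized by the bundle associated to $V$ and the source fibre of $R$ at $x$.

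**Corollary 7.1.** *Every compact Hamiltonian $\mathcal G$-space satisfies*
$$Q(M)=\sum_\lambda Q(S_\lambda)\,Q(M_\lambda).$$
*In particular, every compact prequantized symplectic groupoid satisfies the Peter–Weyl formula*
$$Q(\mathcal G)=\sum_\lambda Q(S_\lambda)^2.$$

*Proof.* Apply (3) to $N=\mathcal G$ with its right action. Its moment map $s$ is a submersion, $N\circ M=M$, and $N_{\lambda^*}=S_\lambda$. For $M=\mathcal G$ with its left action, $M_\lambda$ is the complex conjugate of $S_\lambda$, which has the same index. ∎

A map from $M$ to a manifold with corners $B_M$ is a *locally toric Lagrangian fibration* if, locally over $B_M$, it is symplectically isomorphic to the standard moment map $\mathbb C^n\to\mathbb R^n_{\geq0}$ over an open set.

**Corollary 7.2.** *Let $M$ be a compact locally toric Lagrangian fibration of any dimension, with prequantum line bundle $L$. Then $Q(M)$ is the number of fibres on which $L$ has a nonzero parallel section.*

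*Proof.* Consider the local functions on $B_M$ whose Hamiltonian flow, lifted to $L$ by (1), is $2\pi$-periodic. They form a local system $\Lambda$ of rank $n+1$, generated by $1$ and suitably shifted action variables. Evaluation gives a section $\phi$ of $\mathrm{Hom}(\Lambda,\mathbb R)$, which is an immersion into the hyperplane $\phi(1)=1$ in flat trivializations.

Extend $\Lambda$ and $\phi$ to a small open thickening $X$ of $B_M$. Put $R=\Lambda\otimes S^1$ and $\theta=\langle\phi,k^{-1}dk\rangle$. Then $M$ is a Hamiltonian space for the symplectic torus bundle $R/S^1$, whose orbits are points.

The states over $B_M$ are the points where $\phi$ is integral. These are exactly the points whose fibre carries a nonzero parallel section. Near such a fibre, $(M,L)$ is isomorphic to $\big((\mathbb{CP}^1)^n,\mathcal O(2)^{\boxtimes n}\big)$ near the fibre over a lattice point of $[0,2]^n$. That weight has multiplicity one, so $Q(M_\lambda)=1$. Apply Corollary 7.1. ∎
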